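\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vt}{\vartheta}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.}

\begin{document}
\title{On Minkowski Norms with Indicatrix\\ of Constant Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hessian of a Minkowski norm induces a Riemannian metric on its indicatrix. We prove that in dimension $n\ge 3$ this metric has constant sectional curvature only when the norm is Euclidean. No reversibility, symmetry or analyticity is assumed. In particular, the Laugwitz conjecture is true. As applications, we obtain rigidity theorems for $S3$-like Finsler metrics, for Landsberg metrics, and for Lagrangian submanifolds of constant positive curvature.
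\end{abstract}

\section{Introduction}

A basic problem in Finsler geometry is to recognize the Riemannian metrics from the geometry of their tangent spaces. A Minkowski norm $F$ on $\R^n$ defines the Hessian metric
\[
g=g_{ij}(y)\,dy^idy^j,\qquad g_{ij}:=\tfrac12[F^2]_{y^iy^j},
\]
on $\R^n\setminus\{0\}$, and $g$ induces a metric $h$ on the indicatrix $\Sigma=\{F=1\}$. The norm is called Euclidean if the $g_{ij}$ are constant. Deicke's theorem says that it is enough for $\det(g_{ij})$ to be constant (\cite{De}). In 1965 Laugwitz conjectured that for $n\ge3$ it is also enough for $g$ to be flat (\cite{La}). Flatness of $g$ means that $h$ has constant curvature $1$. For $n=2$ it holds for every norm.

Brickell proved the conjecture for reversible norms, that is, under the condition $F(-y)=F(y)$ (\cite{Br}; see also \cite{Sc} and \cite[Chapter 14]{BCS}). Xu and Matveev proved it for norms invariant under $SO(k)\times SO(n-k)$ (\cite{XM}), and Xu extended this to norms induced by isoparametric foliations of the sphere (\cite{Xu}). As far as we know, the general case has remained open in every dimension $n\ge3$. The problem is global. There are many local solutions, and Asanov's Finsleroid norms have an indicatrix of constant curvature, being singular only along one axis (\cite{As}).

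In this paper we prove the conjecture, and we allow any value of the constant.

\begin{thm}\label{th1}
Let $F$ be a Minkowski norm on $\R^n$, $n\ge3$. Then its indicatrix $(\Sigma,h)$ has constant sectional curvature if and only if $F$ is Euclidean. In particular, if the Hessian metric $g$ is flat, then $F$ is Euclidean.
\end{thm}

The curvature of the Hessian metrics of the tangent spaces of a Finsler manifold is known as the $v$-curvature $S_{ijkl}$. A Finsler metric is called {\it $S3$-like} if, at each point of each indicatrix, the sectional curvature of $h$ does not depend on the plane (cf. \cite{Ma}). All Finsler metrics below are smooth and strongly convex on the whole slit tangent bundle.

\begin{cor}\label{cor1}
A Finsler metric $F$ on a connected $n$-dimensional manifold is Riemannian in each of the following cases:
\begin{enumerate}
\item[{\rm (i)}] $n\ge3$ and $S_{ijkl}=0$;
\item[{\rm (ii)}] $n\ge4$ and $F$ is $S3$-like;
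\item[{\rm (iii)}] $n\ge3$, $F$ is a Landsberg metric, and $F$ is Euclidean on one tangent space.
\end{enumerate}
\end{cor}

Li and Liu recently showed that fibrewise real-analytic Landsberg metrics in dimension $n\ge4$ are Berwald (\cite{LL}). Case (iii) requires no analyticity and includes $n=3$.

Theorem \ref{th1} comes from a statement about cubic forms on the round sphere. For a symmetric cubic form $C$, let $C_X$ be the symmetric operator given by $\la C_XY,Z\ra=C(X,Y,Z)$, and put $(X\wedge Y)Z:=\la Y,Z\ra X-\la X,Z\ra Y$.

\begin{thm}\label{th2}
Let $C$ be a smooth symmetric cubic form on a round sphere $S^m$, $m\ge2$. Suppose that $\nabla C$ is totally symmetric and that
\be\label{main}
[C_X,C_Y]=a\,X\wedge Y
\ee
for some constant $a$. Then $a=0$ and $C=0$.
\end{thm}

The same equations govern Lagrangian submanifolds of constant curvature, whose local structure is studied in \cite{CDVV} and \cite{To}.

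\begin{cor}\label{cor2}
A complete connected Lagrangian submanifold of dimension $m\ge2$ and of constant positive sectional curvature, immersed in a complex space form, is totally geodesic.
\end{cor}

The proof has some resemblance to the work of Shen and Yang on square metrics of scalar flag curvature (\cite{SY}). They read the curvature equation modulo suitable polynomials in the direction variable and obtain divisibility relations. They then pass to a metric of constant curvature together with a closed 1-form, and conclude by compactness. In our main case $a=0$, the polynomials are the differences of the eigenvalues of $C_X$, which are linear in $X$. The connection forms of an eigenframe turn out to be divisible by them (Lemma \ref{lem32} below). The quotients are the rotation coefficients of the classical Darboux--Egorov system (cf. \cite{Du}).

The difficulty is that these quotients may have poles where eigenvalues vanish, and for a smooth $C$ we know nothing about the shape of that set. We deal with it in two steps. In Section \ref{sec4} we deform the connection to show that the eigenvalues are exact 1-forms, and we prove a Sard theorem for their primitives. This produces a compact surface on which only two eigenvalues can vanish. In Section \ref{sec5} we show that near a zero of $C$ on that surface the remaining quotient increases along an area-preserving flow, and we derive a contradiction from recurrence. Three auxiliary arguments adapt known ones: Lemma \ref{lem33} is a relative nullity argument in the manner of Ferus \cite{Fe}, Lemma \ref{lem41} uses the integration by parts behind the adiabatic theorem \cite{Ka}, and Lemma \ref{lem42} uses Yomdin's approach to Sard's theorem \cite{Yo}.

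\section{Preliminaries}

A Minkowski norm is a positively $1$-homogeneous function $F$ on $\R^n$ which is positive and $C^\infty$ away from the origin, and for which $(g_{ij})$ is positive definite. Its Cartan tensor
\[
C_{ijk}:=\tfrac12\,\partial g_{ij}/\partial y^k
\]
is symmetric, satisfies $C_{ijk}y^k=0$, and vanishes exactly when $F$ is Euclidean. The Christoffel symbols of $g$ are $C^i_{jk}$. Hence
\[
\nabla_lC_{ijk}=\partial C_{ijk}/\partial y^l-C^p_{li}C_{pjk}-C^p_{lj}C_{pik}-C^p_{lk}C_{pij}
\]
is totally symmetric, and the curvature of $g$ is $R(X,Y)=-[C_X,C_Y]$.

The position vector $y$ is a unit normal of $\Sigma$, with $\nabla_Xy=X$ and $C_y=0$. So the restriction of $C$ to $\Sigma$ has totally symmetric covariant derivative with respect to $h$, and the Gauss equation reads
\be\label{gauss}
R^h(X,Y)=X\wedge Y-[C_X,C_Y].
\ee

On any Riemannian manifold, we call a symmetric cubic form $C$ {\it Codazzi} if $\nabla C$ is totally symmetric, and {\it commuting} if $[C_X,C_Y]=0$ for all $X,Y$. Tensors carry the Hilbert--Schmidt norm. The trace $T(X):={\rm tr}\,C_X$ of a Codazzi form is a closed 1-form, because $\nabla T$ is symmetric.

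If $C$ is commuting, then at each point the operators $C_X$ have a common orthonormal eigenbasis $e_1,\dots,e_m$, with dual basis $\theta_1,\dots,\theta_m$. Since $C(\cdot,e_j,e_k)=0$ for $j\ne k$, we have
\be\label{nf}
C=\sum_j\lambda_j\theta_j^3,\qquad T=\sum_j\lambda_j\theta_j,\qquad |C|^2=|T|^2=\sum_j\lambda_j^2 .
\ee
The number of nonzero $\lambda_j$ is called the {\it rank} of $C$ at the point.

We will need one fact from real algebraic geometry (\cite[Chapter 4]{YC}).

\begin{lem}\label{lem21}
For all integers $p,d\ge1$ there is a constant $A$ with the following property. Let a subset of the ball of radius $2$ in $\R^p$ be defined by at most $d$ polynomial equations and inequalities of degree at most $d$. Then it has at most $A$ connected components, and any two points of a component are joined in that component by a piecewise smooth curve of length at most $A$.
\end{lem}

\section{Commuting cubic forms}\label{sec3}

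In this section and the next, $C$ is a commuting Codazzi form on the unit sphere $S^m\subset\R^{m+1}$, $m\ge2$.

At $x\in S^m$ we extend $C$ to $\R^{m+1}$ by $C(x,\cdot,\cdot)=0$. Then $X\mapsto C_X$ is a 1-form on $S^m$ with values in the symmetric matrices of size $m+1$. We denote it by $C$ as well. For tangent vector fields $X,Y,Z$, the ordinary derivative $X(C_Y)$ of the matrix $C_Y$ is given by
\[
X(C_Y)Z=(\nabla_XC)_YZ+C_{\nabla_XY}Z-C(X,Y,Z)x,\qquad X(C_Y)x=-C_YX .
\]
Antisymmetrizing in $X,Y$ and using the two hypotheses on $C$, we obtain
\be\label{flat}
dC=0,\qquad C\wedge C=0 .
\ee

Define
\[
E:=\big\{(x,e)\in S^m\times S^m:\ C_x(e,\cdot,\cdot)=\lambda\,\la e,\cdot\ra\la e,\cdot\ra\ \text{ for some }\lambda>0\big\}.
\]
Here $\lambda=C_x(e,e,e)$ is a continuous function on $E$, and the sets $\{\lambda\ge\rho\}\subset E$ are compact for $\rho>0$. Choose the signs of the $e_j$ in (\ref{nf}) so that $\lambda_j\ge0$. Then the points of $E$ over $x$ are exactly the $(x,e_j)$ with $\lambda_j>0$. In particular, different points of $E$ over $x$ are given by orthogonal tangent vectors.

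\begin{lem}\label{lem31}
$E$ is a smooth manifold, and the projection $E\to S^m$ is a local diffeomorphism.
\end{lem}

{\it Proof :} Let $(x_0,e_0)\in E$ and extend $e_0$ to a vector field $X_0$. The matrix $C_{X_0}$ has a simple positive eigenvalue at $x_0$, with eigenvector $e_0$. So near $x_0$ it has a simple positive eigenvalue with a smooth unit eigenvector $e(x)$, where $e(x_0)=e_0$. By commutativity, $C_Xe=\vt(X)e$ for some 1-form $\vt$. The symmetry of $C$ gives $\vt=\lambda\la e,\cdot\ra$, and $\lambda>0$ near $x_0$. Thus the graph of $e$ lies in $E$. By the orthogonality noted above, it is a neighborhood of $(x_0,e_0)$ in $E$. \qed

\bigskip

We identify the tangent spaces of $E$ with those of $S^m$. On $E$ we have the vector-valued function $e$ and the nowhere vanishing 1-form $\vt:=\lambda\la e,\cdot\ra$. They satisfy
\be\label{eig}
C_Xe=\vt(X)e .
\ee
The next lemma is the divisibility relation on which the rest of the paper depends.

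\begin{lem}\label{lem32}
The form $\vt$ is closed, and there is a smooth map $W:E\to\R^{m+1}$ such that
\be\label{div}
de(Y)=\big(\vt(Y)-C_Y\big)W
\ee
for all tangent vectors $Y$. Moreover,
\be\label{W}
\la W,e\ra=0,\qquad \la W,x\ra=-1/\lambda,\qquad (\vt-C)\wedge dW=0 .
\ee
\end{lem}

{\it Proof :} Differentiating (\ref{eig}) and using (\ref{flat}), we get
\[
(\vt-C)\wedge de=d\vt\cdot e .
\]
The symmetric matrices $\vt(X)-C_X$ annihilate $e$, so the left side is orthogonal to $e$. Hence $d\vt=0$ and $(\vt-C)\wedge de=0$. Evaluate the last equation on the pair $(e,Y)$. The matrix $\vt(e)-C_e$ is $\lambda$ times the orthogonal projection onto $e^\perp$, and $de(Y)\perp e$. Therefore
\[
\lambda\,de(Y)=\big(\vt(Y)-C_Y\big)\,de(e).
\]
This is (\ref{div}) with $W:=de(e)/\lambda$. The first two equations in (\ref{W}) follow by differentiating $\la e,e\ra=1$ and $\la e,x\ra=0$ along $e$. The third is the exterior derivative of (\ref{div}). \qed

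\bigskip

In terms of an eigenframe, (\ref{div}) says that the connection form $\la de_j,e_k\ra$ is a multiple of $\lambda_j\theta_j-\lambda_k\theta_k$. Our first application concerns the rank.

\begin{lem}\label{lem33}
If $C$ is not identically zero, then it has rank $m$ on a nonempty open set.
\end{lem}

{\it Proof :} Let $k\ge1$ be the maximal rank, and let $\Omega$ be the open set where it is attained. Suppose $k<m$. Locally on $\Omega$, the manifold $E$ consists of $k$ smooth sections $e_1,\dots,e_k$. Let $W_1,\dots,W_k$ be the corresponding values of $W$, and let $D$ be the tangent distribution of rank $m-k$ orthogonal to all the $e_j$.

For $Y\in D$ we have $C_Y=0$ and $\vt(Y)=0$ on every section. So $de_j(Y)=0$ by (\ref{div}). Evaluating the third equation of (\ref{W}) on $(e_j,Y)$ shows that $dW_j(Y)$ is parallel to $e_j$. Since $\la dW_j(Y),e_j\ra=-\la W_j,de_j(Y)\ra=0$, we get $dW_j(Y)=0$. Thus the $e_j$ and the $W_j$ are constant along all curves tangent to $D$.

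Fix $x_0\in\Omega$, and put $e_j^0:=e_j(x_0)$ and $W_j^0:=W_j(x_0)$. Let $S_0$ be the great sphere orthogonal to $e_1^0,\dots,e_k^0$. It has dimension $m-k\ge1$. Define
\[
U:=\big\{x\in S_0:\ (x,e_j^0)\in E\ \text{ and }\ W(x,e_j^0)=W_j^0\ \text{ for } j=1,\dots,k\big\}.
\]
Then $x_0\in U\subset\Omega$.

Starting at a point of $U$ and composing the flows of a local frame of $D$, we obtain an $(m-k)$-dimensional disc on which the $e_j$ and the $W_j$ are constant. This disc lies in $S_0$, and hence in $U$. So $U$ is open in $S_0$. On $U$ we have by (\ref{W})
\[
\lambda(x,e_j^0)=-1/\la W_j^0,x\ra\ge 1/|W_j^0| .
\]
Since the sets $\{\lambda\ge\rho\}$ are compact, $U$ is also closed. Hence $U=S_0$. Then $\la W_1^0,x\ra<0$ for all $x\in S_0$, which is impossible because $S_0=-S_0$. \qed

\section{A deformation and compact leaves}\label{sec4}

We now show that almost all leaves of the foliation $\vt=0$ of $E$ are compact. We begin by deforming the trivial connection on $S^m\times\mathbb{C}^{m+1}$ to
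\[
d-izC,\qquad z\in\R .
\]
These connections are unitary, and by (\ref{flat}) they are flat. As $S^m$ is simply connected, they have trivial holonomy.

\begin{lem}\label{lem41}
There is a smooth function $u$ on $E$ with $du=\vt$.
\end{lem}

{\it Proof :} Let $\gamma:[0,1]\to E$ be a smooth loop, and put $v(t):=\int_0^t\vt(\gamma')$. We must show that $v(1)=0$. For $z\ne0$, let $\Psi(t)\in\mathbb{C}^{m+1}$ be the solution of
\[
\Psi'=izC_{\gamma'}\Psi,\qquad \Psi(0)=e(\gamma(0)).
\]
Then $|\Psi|=1$ and $\Psi(1)=\Psi(0)$. Extend $\la\,,\ra$ complex bilinearly, and define
\[
p:=\exp(-izv)\la\Psi,e\ra,\qquad q:=\exp(-izv)\la\Psi,W\ra .
\]
By (\ref{eig}) and (\ref{div}),
\[
p'=\exp(-izv)\big\la\Psi,(\vt(\gamma')-C_{\gamma'})W\big\ra,\qquad
q'=-iz\,p'+\exp(-izv)\la\Psi,W'\ra .
\]
Integrating the second equation, we get
\[
|p(1)-p(0)|\le\frac1{|z|}\Big(2\max_\gamma|W|+\int_0^1|W'|\,dt\Big).
\]
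Here $p(0)=1$ and $p(1)=\exp(-izv(1))$. So $\exp(-izv(1))\to1$ as the real number $z$ tends to infinity. This forces $v(1)=0$. \qed

\bigskip

The function $u$ has no critical points. But $E$ need not be compact, and $|du|=\lambda$ tends to zero at infinity in $E$. The next lemma is a Sard theorem for the critical values at infinity.

\begin{lem}\label{lem42}
For almost every $t\in\R$, all connected components of $u^{-1}(t)$ are compact.
\end{lem}

{\it Proof :} Put $V_\rho:=u(\{\lambda=\rho\})$, a compact subset of $\R$. If a component of $u^{-1}(t)$ is not compact, then $\lambda$ has infimum zero on it. By connectedness, $t\in V_\rho$ for all sufficiently small $\rho>0$. By Fatou's lemma, it is therefore enough to prove that the Lebesgue measure of $V_\rho$ tends to zero with $\rho$.

Write $\rho=r^m$ with $r$ small. The constants $A_1,A_2,A_3$ below do not depend on $r$. Extend $x\mapsto C_x$ smoothly to $\R^{m+1}$, and cover $S^m$ by at most $A_1r^{-m}$ closed balls of radius $r$ centered on $S^m$. For such a ball $B$, let $C^B$ be the Taylor polynomial of $C$ of degree $m$ at its center. Then
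\[
|C-C^B|\le\eta:=A_2r^{m+1}\quad\text{on } B .
\]
Define
\[
Z_B:=\big\{(x,e)\in(B\cap S^m)\times S^m:\ |C^B_x(e,\cdot,\cdot)-\rho\,e\otimes e|\le\eta\big\}.
\]
This set contains every point of $E$ over $B$ at which $\lambda=\rho$. Rescale $B$ to the unit ball and apply Lemma \ref{lem21}. We find that $Z_B$ has at most $A_3$ components, and that two points of a component are joined in it by a curve whose projection to $B$ has length at most $A_3r$.

Next we map $Z_B$ to $E$. Take $r$ so small that $\varepsilon:=2\eta/\rho=2A_2r\le1/10$. For $(x,e)\in Z_B$ we have
\be\label{app}
|C_x(e,\cdot,\cdot)-\rho\,e\otimes e|\le\varepsilon\rho .
\ee
Use (\ref{nf}) at $x$ with $\lambda_j\ge0$, add $e_0:=x$ and $\lambda_0:=0$, and write $e=\sum a_je_j$. In this basis $C_x(e,\cdot,\cdot)$ is diagonal, with entries $\lambda_ja_j$. The off-diagonal part of (\ref{app}) gives $1-\sum a_j^4\le\varepsilon^2$. Hence $a_j^2\ge1-\varepsilon^2$ for some $j$. For this $j$, the diagonal part gives $|\lambda_ja_j-\rho a_j^2|\le\varepsilon\rho$. It follows that
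\[
a_j>0.9,\qquad 0<\lambda_j\le2\rho .
\]
So $(x,e_j)\in E$, and it is the only point of $E$ over $x$ whose vector has inner product greater than $0.9$ with $e$. By this uniqueness and Lemma \ref{lem31}, the map
\[
\pi:Z_B\to E\cap\{\lambda\le2\rho\},\qquad \pi(x,e):=(x,e_j),
\]
is continuous. It preserves $x$, and it fixes the points of $E\cap Z_B$.

Since $|du|=\lambda$, the oscillation of $u\circ\pi$ on each component of $Z_B$ is at most $2\rho A_3r$. Therefore $V_\rho$ has measure at most
\[
A_1r^{-m}\cdot A_3\cdot2\rho A_3r=2A_1A_3^2\,r ,
\]
which tends to zero. \qed

\bigskip

Intersecting $m-2$ compact leaves reduces the problem to a surface.

\begin{thm}\label{th43}
Suppose that $C$ is not identically zero. Then there is a closed connected surface $N$, immersed in $S^m$, such that the restriction $C'$ of $C$ to $TN$ has the following properties:
\begin{enumerate}
\item[{\rm (i)}] $C'$ is commuting and Codazzi for the induced metric;
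\item[{\rm (ii)}] $C'$ has a zero, but it is not identically zero;
\item[{\rm (iii)}] the Gauss curvature of $N$ equals $1$ at every zero of $C'$.
\end{enumerate}
\end{thm}

{\it Proof :} By Lemma \ref{lem33}, over some open set $E$ consists of $m$ smooth sections $e_1,\dots,e_m$. The functions $u_k(x):=u(x,e_k(x))$ are submersions. By Lemma \ref{lem42}, we can choose a point $x_0$ of this open set such that, for $k=3,\dots,m$, the component $L_k$ of $u^{-1}(u_k(x_0))$ through $(x_0,e_k(x_0))$ is compact. Put
\[
P:=\big\{(x,f_3,\dots,f_m):\ (x,f_k)\in L_k,\ \ \la f_j,f_k\ra=0\ \text{ for } j\ne k\big\}.
\]
For $m=2$ this means $P=S^2$. The set $P$ is compact. Near each of its points, the $f_k$ extend to mutually orthogonal local sections of $E$, and $P$ is given by the $m-2$ equations $u(x,f_k(x))=u_k(x_0)$. Their differentials are nonzero multiples of the forms $\la f_k,\cdot\ra$, so they are independent. Hence $P$ is a closed surface immersed in $S^m$, with orthonormal normal frame $f_3,\dots,f_m$. Let $N$ be its component through $(x_0,e_3(x_0),\dots,e_m(x_0))$.

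For $X$ tangent to $N$, equation (\ref{eig}) gives
\be\label{normal}
C_Xf_k=0 .
\ee
So $C_X$ preserves $TN$, and $C'$ is commuting. By (\ref{normal}), the second fundamental form of $N$ does not contribute to the covariant derivative of $C'$. That derivative is thus the restriction of $\nabla C$, and (i) follows.

At $x_0$ the tangent plane of $N$ is spanned by $e_1,e_2$, so $C'\ne0$ there. The closed form $T$ on $S^m$ is the differential of a function $\tau$. By (\ref{normal}), the trace of $C'$ is the restriction of $d\tau$ to $N$. It vanishes at a point where $\tau|_N$ is maximal, and by (\ref{nf}) so does $C'$. This proves (ii).

Finally, let $W_k:=W(x,f_k)$. For $X,Y$ tangent to $N$, equations (\ref{div}) and (\ref{normal}) give
\[
\la df_k(X),Y\ra=-C(X,Y,W_k)=-C'(X,Y,W_k^{\top}),
\]
where $W_k^\top$ is the component of $W_k$ tangent to $N$. So the second fundamental form of $N$ in $S^m$ vanishes at the zeros of $C'$. Now (iii) follows from the Gauss equation. \qed

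\section{Cubic forms on closed surfaces}\label{sec5}

In this section we show that the surface of Theorem \ref{th43} cannot exist.

\begin{thm}\label{th51}
Let $C$ be a commuting Codazzi form on a closed connected Riemannian surface $N$. Suppose that the Gauss curvature $K$ is positive at every zero of $C$. Then either $C$ has no zeros or $C$ is identically zero.
\end{thm}

{\it Proof :} Suppose that $C$ has a zero and is not identically zero. Then $M:=\max|\nabla C|$ is positive. Let $\tilde N$ be the set of orthonormal frames $(e_1,e_2)$, at points where $C\ne0$, in which
\[
C=\lambda_1\theta_1^3+\lambda_2\theta_2^3 .
\]
Now the $\lambda_j$ may have either sign. Where $C\ne0$, the unordered pair of lines $\R e_1,\R e_2$ is unique. It is also smooth: a line with $\lambda_j\ne0$ is smooth by the argument of Lemma \ref{lem31}, and the other line is its orthogonal complement. So $\tilde N$ is an eight-sheeted covering of $\{C\ne0\}$. It has finite area, and the sets $\{|C|\ge\varepsilon\}\subset\tilde N$ are compact for $\varepsilon>0$.

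Put $\omega:=\la\nabla e_1,e_2\ra$. The structure equations are
\[
d\theta_1=\omega\wedge\theta_2,\qquad d\theta_2=-\omega\wedge\theta_1,\qquad d\omega=-K\,\theta_1\wedge\theta_2 .
\]
We have $(\nabla_XC)(e_j,e_j,e_j)=X\lambda_j$ and
\be\label{dC}
(\nabla_XC)(e_1,e_1,e_2)=\lambda_1\omega(X),\qquad(\nabla_XC)(e_1,e_2,e_2)=-\lambda_2\omega(X).
\ee
The symmetry of $\nabla C$ therefore gives
\be\label{cod}
e_2\lambda_1=\lambda_1\omega(e_1),\qquad e_1\lambda_2=-\lambda_2\omega(e_2),\qquad\lambda_1\omega(e_2)+\lambda_2\omega(e_1)=0 .
\ee
The first two equations say that $\lambda_1\theta_1$ and $\lambda_2\theta_2$ are closed. The third is again the divisibility relation:
\[
\omega=\beta\sigma,\qquad\sigma:=\lambda_1\theta_1-\lambda_2\theta_2 ,
\]
for a smooth function $\beta$ on $\tilde N$. By (\ref{dC}) we have $|C||\omega|\le M$. Since $|\sigma|=|C|$, the size of $\beta$ near the zeros of $C$ is controlled by
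\be\label{pole}
|\beta|\le M/|C|^2 .
\ee

Consider the vector field
\[
Y:=\lambda_2e_1+\lambda_1e_2
\]
on $\tilde N$. Its interior product with $\theta_1\wedge\theta_2$ is the closed form $-\sigma$, so its flow preserves area. Since $|Y|=|C|$ and $\big|d|C|\big|\le M$, we have
\be\label{speed}
\big|Y\log|C|\big|\le M .
\ee
Hence no orbit reaches the zeros of $C$ in finite time, and the flow is complete. Evaluating $d\beta\wedge\sigma=d\omega=-K\,\theta_1\wedge\theta_2$ on $(e_1,e_2)$, we obtain
\be\label{mono}
Y\beta=K .
\ee

By compactness, there are $\varepsilon,\kappa>0$ such that $K\ge\kappa$ wherever $|C|\le\varepsilon$. Let $0<\delta<\varepsilon$. Since $N$ is connected, the open set $\{0<|C|<\delta\}$ is not empty. By the Poincar\'e recurrence theorem, there is a point $p\in\tilde N$ over this set which is recurrent both forward and backward in time.

Neither half-orbit of $p$ can stay in $\{|C|\le\varepsilon\}$. Otherwise $|\beta|$ would tend to infinity along it by (\ref{mono}), contrary to recurrence. So there are times $t_-<0<t_+$ at which $|C|=\varepsilon$, with $|C|\le\varepsilon$ on the orbit between them. From (\ref{mono}) and (\ref{pole}) we get
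\[
\kappa\,(t_+-t_-)\le\beta(t_+)-\beta(t_-)\le2M/\varepsilon^2 .
\]
On the other hand, (\ref{speed}) gives $t_+\ge M^{-1}\log(\varepsilon/\delta)$. Thus
\[
\log(\varepsilon/\delta)\le 2M^2/(\kappa\varepsilon^2)
\]
for every $\delta\in(0,\varepsilon)$. This is false for small $\delta$. \qed

\section{Proofs of the main results}

{\it Proof of Theorem \ref{th2} :} Rescaling the metric only multiplies $a$ by a positive constant. So we may assume that $S^m$ is the unit sphere.

\bigskip

\noindent{\bf Case I:} Assume $a>0$. Taking the double trace of (\ref{main}) gives
\[
|T|^2-|C|^2=a\,m(m-1).
\]
So $T$ has no zeros. But $T$ is closed, hence exact, and it vanishes at a maximum point of its primitive. This case does not occur.

\bigskip

\noindent{\bf Case II:} Assume $a<0$, and write $a=-b^2$. On the bundle $TS^m\oplus\R$, with the direct sum metric and connection, define symmetric operators
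\[
\hat C_X(v,s):=\big(C_Xv+bsX,\ b\la X,v\ra\big).
\]
Then $d^\nabla\hat C=0$, and
\[
[\hat C_X,\hat C_Y](v,s)=\big([C_X,C_Y]v+b^2(X\wedge Y)v,\ 0\big)=0 .
\]
Let $\hat e=(v,s)$ be a common unit eigenvector at a point, with $\hat C_X\hat e=\vt(X)\hat e$. The second component gives $b\la\cdot,v\ra=s\vt$. So $\hat e$ is proportional to $(\vt^\sharp,b)$, where $\vt^\sharp$ is the vector dual to $\vt$. Moreover $\vt\ne0$, since $\hat C_X(0,1)=(bX,0)$.

It follows that at each point the $m+1$ eigenvalue forms $\vt$ are distinct and nonzero. Being distinct, they are locally smooth. As $S^m$ is simply connected, they are globally defined. Applying $d^\nabla$ to $\hat C\hat e=\vt\hat e$ and pairing with $\hat e$, we get $d\vt=0$, as in Lemma \ref{lem32}. But a closed 1-form on $S^m$ has a zero. This case does not occur either.

\bigskip

\noindent{\bf Case III:} Assume $a=0$. If $C$ were not identically zero, Theorem \ref{th43} would give a surface contradicting Theorem \ref{th51}. Hence $C=0$. \qed

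\bigskip

{\it Proof of Theorem \ref{th1} :} The indicatrix of a Euclidean norm is a unit sphere. Conversely, suppose that $(\Sigma,h)$ has constant curvature $c$. Since $\Sigma$ is diffeomorphic to $S^{n-1}$ and $n-1\ge2$, it is compact and simply connected. So $c>0$ and $(\Sigma,h)$ is a round sphere. By (\ref{gauss}), the Cartan tensor satisfies (\ref{main}) on $\Sigma$ with $a=1-c$. By Theorem \ref{th2} it vanishes on $T\Sigma$. Since $C_y=0$ and $C$ is homogeneous, it vanishes identically, and $F$ is Euclidean.

If $g$ is flat, then $[C_X,C_Y]=0$, and $h$ has constant curvature $1$ by (\ref{gauss}). This gives the last assertion. \qed

\bigskip

{\it Proof of Corollary \ref{cor1} :} By Theorem \ref{th1}, it suffices to see that every indicatrix has constant curvature. In case (i) this follows from (\ref{gauss}). In case (ii) it follows from Schur's theorem, since the indicatrices have dimension at least $3$. In case (iii) we use that parallel translation of a Landsberg metric along any curve is an isometry between the indicatrices at its ends (\cite{Ic}). All the indicatrices are therefore isometric to the unit sphere. \qed

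\bigskip

{\it Proof of Corollary \ref{cor2} :} Let $c>0$ be the curvature of the submanifold, and let $4\tilde c$ be the holomorphic sectional curvature of the ambient space. The universal cover of the submanifold is a round sphere. Let $J$ be the complex structure and $\mathrm{II}$ the second fundamental form. Then $C(X,Y,Z):=\la\mathrm{II}(X,Y),JZ\ra$ is a symmetric cubic form on this sphere. The equations of Codazzi and Gauss say that $\nabla C$ is totally symmetric and that $[C_X,C_Y]=(c-\tilde c)\,X\wedge Y$. By Theorem \ref{th2}, $C=0$. \qed

\end{document}
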